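\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Global rigidity of higher rank actions by non-invertible Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a higher rank abelian semigroup of smooth local diffeomorphisms of a torus or a nilmanifold is smoothly conjugate to a semigroup of affine maps, provided that it contains one Anosov map and has no rank one factor. This was known when the maps are invertible and when one of them is expanding. In the remaining case a single Anosov map is in general not even topologically conjugate to its linear part. The method combines exponential growth along dual orbits with a $p$-adic splitting of the lattice.
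\end{abstract}
\maketitle

\section{Introduction and main result}

Let $N$ be a simply connected nilpotent Lie group, $\Gamma\subset N$ a lattice and $M=\Gamma\backslash N$. Let $\alpha$ be an action of the semigroup $\ZZ_+^k$ on $M$ by $C^\infty$ local diffeomorphisms. The induced maps of $H_1(M,\QQ)$ are invertible and commute, so they generate a representation of $\ZZ^k$. Its joint eigenvalues are homomorphisms $\lambda:\ZZ^k\to\CC^*$. We say that $\alpha$ has \emph{no rank one factor} if every group $\lambda(\ZZ^k)$ has rank at least two. For actions by diffeomorphisms this is the usual condition \cite[Section 2.5]{RW}.

\begin{definition}
A local diffeomorphism of a closed manifold is an \emph{Anosov map} if its lift $F$ to the universal cover is uniformly hyperbolic. That is, there is a continuous invariant splitting $E^s\oplus E^u$ such that $\norm{DF^j|_{E^s}}$ and $\norm{DF^{-j}|_{E^u}}$ decay exponentially, uniformly in the base point.
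\end{definition}

This notion goes back to Ma\~n\'e and Pugh \cite{MP} and Przytycki \cite{Pr}. Its two extreme cases are Anosov diffeomorphisms and expanding maps, and in both of them higher rank actions are known to be algebraic. For diffeomorphisms, Katok and Spatzier proved local rigidity \cite{KS2} and conjectured global rigidity. On nilmanifolds the conjecture was proved by Fisher, Kalinin and Spatzier \cite{FKS} when there are many Anosov elements, and by Rodriguez Hertz and Wang \cite{RW} in general. Actions containing an expanding map were classified by Spatzier and Yang \cite{SY}.

Each of these global results starts from a topological conjugacy on $M$ and shows that it is smooth. For all other Anosov maps this starting point is missing. A non-invertible, non-expanding Anosov map is not structurally stable \cite{MP,Pr}, because its unstable direction at a point may depend on the choice of a backward orbit. The existence of a conjugacy is itself a rigid property: under suitable assumptions it determines the stable Lyapunov exponents \cite{AGGS,GL}. Algebraic $\ZZ_+^k$ actions of this type already appear in \cite{KS1}, where their first cohomology is computed, but to our knowledge even their local rigidity has remained open. A simple example on $\TT^2$ is generated by
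\[
\begin{pmatrix}3&1\\1&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}8&3\\3&2\end{pmatrix}.
\]
The determinants are $2$ and $7$ and both matrices contract the same line, so no nontrivial element is invertible or expanding.

In this paper we prove global rigidity for arbitrary Anosov maps. A conjugacy always exists on the universal cover, and the first task is to show that it commutes with the deck group. We split each deck transformation in a subgroup of finite index into a $p$-adically stable part and a $p$-adically unstable part. One part is controlled by uniform convergence and the other by exponential mixing.

The second task is smoothness. We follow the strategy of \cite{RW}, crossing the walls of the Weyl chambers one at a time, and we use exponential mixing near a wall as in \cite{FKS}. The elements that we meet on the way are in general not maps of $M$. We therefore replace the Pesin theory and the distributional regularity theorem used in \cite{RW} by direct arguments on the universal cover (Lemmas \ref{le:contract}, \ref{le:smooth} and \ref{le:sub}).

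\subsection{Statement of the main result}
A map of $N$ is \emph{affine} if it is an endomorphism followed by a translation. A map of a quotient of $N$ is affine if its lifts are.

\begin{theorem}\label{th:1}
Let $\alpha$ be an action of $\ZZ_+^k$ by $C^\infty$ local diffeomorphisms of a nilmanifold $M$. Suppose that $\alpha$ contains an Anosov map and has no rank one factor. Then $\alpha$ is conjugate to an action by affine maps, by a $C^\infty$ diffeomorphism homotopic to the identity.
\end{theorem}

The hypotheses are stable under $C^1$-small perturbations of the generators. Hence every smooth action that is $C^1$-close to such an action is smoothly conjugate to an affine one. Products with a nonlinear Anosov map show that the assumption on factors cannot be dropped.

An infranilmanifold is a quotient $\pi\backslash N$ by a group $\pi$ of affine maps acting freely, whose translations form a lattice $\Gamma$ of finite index in $\pi$.

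\begin{corollary}\label{cor:1}
Let $\alpha$ be an action of $\ZZ_+^k$ by $C^\infty$ local diffeomorphisms of an infranilmanifold $\pi\backslash N$. Suppose that for some $q\geq1$ its restriction to $q\ZZ_+^k$ lifts to an action on $\Gamma\backslash N$ satisfying the assumptions of Theorem \ref{th:1}. Then $\alpha$ is $C^\infty$ conjugate to an affine action on an infranilmanifold.
\end{corollary}

\begin{corollary}\label{cor:2}
Let $f$ be a $C^\infty$ Anosov map of $\TT^d$ whose linear part has irreducible characteristic polynomial, and let $g$ be a $C^\infty$ local diffeomorphism commuting with $f$. Then either $f$ and $g$ are simultaneously $C^\infty$ conjugate to affine maps, or $g^q=f^p$ for some $q\geq1$ and $p\in\ZZ$. Here $p<0$ is possible only if $f$ is invertible.
\end{corollary}

\begin{remark}
Irreducibility is automatic for non-expanding Anosov maps of $\TT^2$. Throughout, $M$ carries its standard smooth structure. Exotic structures, which are treated in \cite{RW,SY} for the two extreme cases, are not considered here.
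\end{remark}

\section{Setting of the problem and the scheme of the proof}\label{sec:2}

The proof has five steps.

\smallskip
\noindent\textbf{Step 1}. \emph{Passing to a $\ZZ^2$ action.} Two well chosen elements lift to commuting diffeomorphisms of $N$. A homeomorphism $H$ of $N$ conjugates them to automorphisms, and it extends to a bi-H\"older map of a solenoid $X$ (this section).

\smallskip
\noindent\textbf{Step 2}. \emph{Trivializing cocycles.} Growth along dual orbits gives exponential mixing on $X$. The higher rank trick then shows that H\"older cocycles are cohomologous to constants (Section \ref{sec:3}).

\smallskip
\noindent\textbf{Step 3}. \emph{Descending to $M$.} We show that $H$ commutes with $\Gamma$ (Section \ref{sec:4}).

\smallskip
\noindent\textbf{Step 4}. \emph{Crossing the walls.} Along the stable leaves of a uniformly hyperbolic element, the component of $H$ attached to a wall is a smooth submersion. This makes the adjacent chamber uniformly hyperbolic (Section \ref{sec:5}).

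\smallskip
\noindent\textbf{Step 5}. \emph{Smoothness of $H$.} The map $H^{-1}$ is smooth along every coarse Lyapunov subgroup, and hence smooth (Section \ref{sec:6}).

\smallskip
Fix a left invariant Riemannian metric $d$ on $N$. If $F$ lifts a local diffeomorphism of $M$, then $F(\gamma x)=A(\gamma)F(x)$ for $\gamma\in\Gamma$, where $A$ is an automorphism of $N$ with $A\Gamma\subset\Gamma$. It is called the linear part of $F$. We use the following theorem of Sumi \cite{Su}. See \cite[Chapter 8]{AH} for tori, and also \cite{GL}.

\begin{theorem}\label{th:sumi}
An Anosov map of $M$ has a fixed point, and its linear part $A$ is hyperbolic. If the lift $F$ fixes the identity $e$, there is a homeomorphism $H$ of $N$ at bounded distance from the identity such that $HF=AH$ and both $H$ and $H^{-1}$ are uniformly continuous.
\end{theorem}

No other map $H'$ at bounded distance from the identity satisfies $H'F=AH'$. Indeed, the full $A$-orbit of $H(x)^{-1}H'(x)$ would be bounded.

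The next lemma shows that it is enough to conjugate one Anosov element.

\begin{lemma}\label{le:affine}
Let $\phi:N\to N$ be continuous, with $\phi(\gamma x)=B(\gamma)\phi(x)$ for an endomorphism $B$ of $N$ and all $\gamma$ in some lattice. Suppose that $\phi A=A'\phi$, where $A$ is an automorphism and $A'$ is an invertible affine map with hyperbolic linear part. Then $\phi$ is affine.
\end{lemma}
\begin{proof}
Write $\phi(x)=B(x)w(x)$ with $w$ bounded, and $A'(x)=yA''(x)$ with $A''$ an automorphism. The equation becomes $BA(x)\,w(Ax)=B'(x)\,A'(w(x))$, where $B'(x)=yA''B(x)y^{-1}$. The polynomial map $B'(x)^{-1}BA(x)$ is bounded, hence trivial. So $w\circ A=A'\circ w$, and every $w(x)$ has a bounded full $A'$-orbit. There is at most one such point, so $w$ is constant.
\end{proof}

\subsection{Reduction to two generators}\label{sec:red}
Let $f=\alpha(n_0)$ be Anosov. For each joint eigenvalue $\lambda$ we have $\abs{\lambda(n_0)}\neq1$. The elements $n$ for which $\lambda(n)$ and $\lambda(n_0)$ are multiplicatively dependent form a subgroup of rank less than $k$. Choose $g=\alpha(n_1)$ with $n_1$ outside all these subgroups.

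The map $g$ sends the finite set of fixed points of $f$ into itself. After replacing $g$ by a power and conjugating by a right translation, we may assume that $f$ and $g$ fix $\Gamma e$. Their lifts $\tilde f$ and $\tilde g$ that fix $e$ commute. Since $D\tilde g^{\pm1}$ is bounded, $\tilde g$ preserves the hyperbolic splitting of $\tilde f$. Hence $f^Lg$ is Anosov for large $L$. We fix such an $L$ and put
\[
F_{(i,j)}=\tilde f^{Li}\tilde g^{j},\qquad (i,j)\in\ZZ^2.
\]
The linear parts generate an action $\rho$ of $\ZZ^2$ by automorphisms of $N$. Every joint eigenvalue of $\rho$ on $N/[N,N]$ is injective on $\ZZ^2$.

Let $a=(1,1)$, $F=F_a$ and $A=\rho(a)$, and let $H$ be given by Theorem \ref{th:sumi}. Uniqueness, applied to $\rho(n)^{-1}HF_n$ for $n\in\ZZ_+^2$, gives
\begin{equation}\label{eq:conj}
HF_n=\rho(n)H,\qquad n\in\ZZ^2.
\end{equation}

\subsection{Some notations}\label{sec:not}
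\begin{enumerate}
\item $\abs n$ is the maximum norm on $\ZZ^2$. The letters $C$ and $c$ denote positive constants that may change from line to line. Norms of $N$-valued maps are taken in exponential coordinates.

\item A function on $N$ is \emph{$\Lambda$-periodic} if it is invariant under left translation by $\Lambda$. Put $\Gamma_j=A^j\Gamma$ and $\Lambda_n=\Gamma\cap\rho(n)^{-1}\Gamma$. Then $\Gamma_{\abs n}\subset\Lambda_n$ and
\begin{equation}\label{eq:equiv}
F_n(\gamma x)=\rho(n)(\gamma)F_n(x),\qquad\gamma\in\Lambda_n.
\end{equation}
To check this, apply $F_q$ to both sides, where $q$ and $n+q$ lie in $\ZZ_+^2$. In particular each $F_n$ has bounded derivatives of all orders.

\item Put $u(x)=x^{-1}H(x)$ and $u_n(x)=x^{-1}\rho(n)^{-1}(F_nx)$. Then $u$ is bounded, $u_n$ is $\Lambda_n$-periodic, and \eqref{eq:conj} reads
\begin{equation}\label{eq:u}
u=u_n\cdot\rho(n)^{-1}(u\circ F_n).
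\end{equation}

\item The \emph{weights} are the linear functionals $\chi=\log\abs\lambda$ on $\RR^2$, where $\lambda$ is a joint eigenvalue of $\rho$ on the Lie algebra $\fn$ of $N$. They are nonzero because $A$ is hyperbolic. We have $\fn=\bigoplus\fn^\chi$ and $[\fn^\chi,\fn^{\chi'}]\subset\fn^{\chi+\chi'}$. The components of the complement of $\bigcup\ker\chi$ are the \emph{chambers}.

\item The \emph{solenoid} $X=\varprojlim\Gamma_j\backslash N$ is the completion of $N$ for
\[
d_X(x,y)=\inf\{d(\gamma x,y)+2^{-j}:j\geq0,\ \gamma\in\Gamma_j\}.
\]
We write $\norm\cdot_\theta$ for the H\"older norm on $X$. Let $m$ be the probability measure on $X$ that projects to Haar measure on each $\Gamma_j\backslash N$, and let $E_j$ be the conditional expectation onto functions on $\Gamma_j\backslash N$. The measure $m$ is invariant under $\rho$ and under right translation by $N$.
\end{enumerate}

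\subsection{Basic facts about the solenoid}
By \eqref{eq:equiv}, the maps $F_n$ and $\rho(n)$ induce bi-Lipschitz maps of $X$. The maps $F^{-j}:\Gamma_j\backslash N\to M$ identify $(X,F)$ with the natural extension of the map induced by $F$ on $M$. The same holds for $A$. In the left trivialization, $DF$ is a uniformly hyperbolic Lipschitz cocycle over $(X,F)$, so its splitting is H\"older on $X$. This splitting is invariant under every $DF_n$.

\begin{lemma}\label{le:holder}
The maps $H$ and $H^{-1}$ are H\"older for $d$ at small distances and induce H\"older homeomorphisms of $X$. The function $u$ is H\"older on $X$.
\end{lemma}
\begin{proof}
By hyperbolicity there is $r>0$ such that $d(x,y)\leq Ce^{-cj}$ whenever $d(F^ix,F^iy)\leq r$ for all $\abs i\leq j$. The same holds for $A$ with any $r$. If $d(x,y)\leq C^{-j}$ with $C$ large, the orbits of $x$ and $y$ under either map stay close for $\abs i\leq j$. With \eqref{eq:conj} and uniform continuity, this shows that $H^{\pm1}$ are H\"older for $d$.

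Let $\gamma\in\Gamma_j$ and $\abs i\leq j$. Then $A^i\gamma\in\Gamma$, and \eqref{eq:equiv} gives
\[
A^i(H(\gamma x))=H(A^i(\gamma)F^ix),\qquad A^i(\gamma H(x))=A^i(\gamma)H(F^ix).
\]
These two points are at distance at most $2\sup_x d(Hx,x)$. Hence $d(H(\gamma x),\gamma H(x))\leq Ce^{-cj}$. Applying $H^{-1}$ gives the same estimate for $H^{-1}$, with a smaller $c$. All the claims follow.
\end{proof}

\section{Orbit growth for the dual action}\label{sec:3}

A \emph{horizontal character} is a homomorphism $\xi:N\to\RR$ with $\xi(\Gamma)\subset\ZZ$. For toral automorphisms, exponential growth along dual orbits is the basic estimate of Damjanovi\'c and Katok \cite{DK}. In our setting the growth may occur only at a $p$-adic place, so we measure it by heights.

\begin{lemma}\label{le:growth}
If $\xi$ and $\xi'=\xi\circ\rho(n)$ are both nonzero horizontal characters, then $\max\{\abs\xi,\abs{\xi'}\}\geq ce^{c\abs n}$.
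\end{lemma}
\begin{proof}
Fix a basis, defined over a number field, in which the dual action is upper triangular. Let $\xi_i$ be the last nonzero coordinate of $\xi$. Then $\xi_i'=\lambda(n)\xi_i$ for a joint eigenvalue $\lambda$, so the logarithmic Weil height satisfies
\[
h(\lambda(n))\leq\log\abs\xi+\log\abs{\xi'}+C.
\]
The function $n\mapsto h(\lambda(n))$ is a multiple of the finite sum $\sum_v\abs{\log\abs{\lambda(n)}_v}$, so it extends to a seminorm on $\RR^2$. Since $\lambda$ is injective, Northcott's theorem shows that each ball of this seminorm contains finitely many integer points. By Minkowski's theorem it is a norm. Thus $h(\lambda(n))\geq c\abs n$.
\end{proof}

Exponential mixing is due to Gorodnik and Spatzier \cite{GS} for automorphisms, and to Spatzier and Yang \cite{SY} for solenoids. We include a proof of the form that we need.

\begin{lemma}\label{le:mix}
For every $\theta\in(0,1]$ there are $C,c>0$ such that
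\[
\Big|\int\varphi\circ\rho(n)\cdot\psi\,dm-\int\varphi\,dm\int\psi\,dm\Big|\leq Ce^{-c\abs n}\norm\varphi_\theta\norm\psi_\theta
\]
for all $n\in\ZZ^2$ and all $\theta$-H\"older functions $\varphi,\psi$ on $X$.
\end{lemma}
\begin{proof}
First let $\varphi$ and $\psi$ be Lipschitz functions on $M$, and write $n=p-q$ with $p,q\in\ZZ_+^2$. Choose $y\in N$ at which no nonzero horizontal character takes an integer value. Then $\Gamma y^t$, $t\geq1$, equidistributes in $M$. So $\int\varphi\circ\rho(n)\cdot\psi\,dm$ is the limit of the averages of $\varphi\otimes\psi$ along the powers of $Y=(\rho(p)y,\rho(q)y)$ in $M\times M$.

By \cite[Theorem 2.9]{GT} there is $K$, depending only on $M$, with the following property for small $\delta$ and all $T$. Either the first $T$ powers of $Y$ equidistribute with error at most $\delta$ times the Lipschitz norm, or there is a nonzero horizontal character $(\xi_1,\xi_2)$ of size at most $\delta^{-K}$ whose value at $Y$ is within $\delta^{-K}/T$ of an integer.

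If the second case occurs for arbitrarily large $T$, then $\xi_1\circ\rho(p)+\xi_2\circ\rho(q)=0$ for some such character, by the choice of $y$. This means $\xi_1\circ\rho(n)=-\xi_2$. Lemma \ref{le:growth} rules this out for $\delta=Ce^{-c\abs n}$, which proves the estimate for Lipschitz functions on $M$.

A $\theta$-H\"older function $\varphi$ on $X$ is within $C2^{-\theta j}\norm\varphi_\theta$ of a function $\varphi_j\circ A^{-j}$, where $\varphi_j$ has Lipschitz norm at most $C^j\norm\varphi_\theta$ on $M$. To see this, mollify $E_j\varphi$. Approximate $\psi$ in the same way, use that $A$ commutes with $\rho(n)$, and take for $j$ a small multiple of $\abs n$.
\end{proof}

The next lemma is the higher rank trick of Katok and Spatzier \cite{KS1}. For abelian $N$ it goes back to Katok and Schmidt \cite{KSc}.

\begin{lemma}\label{le:cocycle}
Let $\beta_n:X\to\RR$, $n\in\ZZ^2$, be a H\"older cocycle over $\rho$. Then
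\[
\beta_n=\kappa(n)+w\circ\rho(n)-w,
\]
where $\kappa$ is a homomorphism and $w$ is H\"older on $X$. If $\beta_a$ is $\Gamma$-periodic, so is $w$.
\end{lemma}
\begin{proof}
After subtracting $\kappa(n)=\int\beta_n\,dm$, we may assume that every $\beta_n$ has mean zero. Let $b=(0,1)$ and
\[
\Sigma_l=\sum_{j\in\ZZ}\int\beta_a\circ\rho(ja+lb)\cdot\beta_a\,dm.
\]
The relation $\beta_a\circ\rho(b)-\beta_a=\beta_b\circ A-\beta_b$ gives $\Sigma_{l+1}=\Sigma_l$. Lemma \ref{le:mix} gives $\Sigma_l\to0$ as $l\to\infty$. So $\Sigma_0=0$. Since correlations decay exponentially, the Birkhoff sums of $\beta_a$ under $A$ are bounded in $L^2$. Hence $\beta_a=w\circ A-w$ with $w\in L^2(m)$.

If $s$ lies in the stable subgroup of $A$, then almost everywhere
\[
w(xs)-w(x)=\sum_{i\geq0}\big(\beta_a(A^ix)-\beta_a(A^i(xs))\big),
\]
because right translation is continuous in $L^2$. A similar formula holds for the unstable subgroup. It follows that $\norm{w(\cdot\,y)-w}_{L^\infty}\leq Cd(e,y)^\theta$ for $y$ near $e$. Next, $E_j(\varphi\circ A)=(E_{j+1}\varphi)\circ A$ and $E_jw\to w$ in $L^2$. Therefore
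\[
w-E_jw=-\sum_{i\geq0}(\beta_a-E_{j+i}\beta_a)\circ A^i .
\]
The right side is $O(2^{-\theta j})$ uniformly, and it vanishes for $j=0$ if $\beta_a$ is $\Gamma$-periodic. So $w$ has a H\"older version with the required property. Finally, $\beta_n-(w\circ\rho(n)-w)$ is $A$-invariant and has mean zero, so it vanishes.
\end{proof}

By Lemma \ref{le:holder}, the first assertion of Lemma \ref{le:cocycle} also holds for H\"older cocycles over the action $F_n$. Put $\mu=(H^{-1})_*m$. For every $\theta$ we likewise obtain $C,c>0$ with
\begin{equation}\label{eq:mix}
\Big|\int\varphi\circ F_n\cdot\psi\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\leq Ce^{-c\abs n}\norm\varphi_\theta\norm\psi_\theta .
\end{equation}

\section{Construction of the conjugacy on $M$}\label{sec:4}

The goal of this section is Proposition \ref{po:descent}. We first identify the measure $\mu$.

\begin{lemma}\label{le:density}
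We have $\mu=\varrho\,m$, where $\varrho$ is a positive H\"older function on $X$.
\end{lemma}
\begin{proof}
By Lemma \ref{le:cocycle}, $\abs{\det DF}=e^\kappa\,(w\circ F)/w$ with $w$ positive and H\"older. Since $F$ maps $\Gamma_j\backslash N$ diffeomorphically onto $\Gamma_{j+1}\backslash N$, we have
\[
\int\varphi\circ F\cdot\abs{\det DF}\,dm=\abs{\det A}\int\varphi\,dm.
\]
So $F$ multiplies the finite measure $w^{-1}m$ by a constant, which must be $1$. Let $\mu'$ be the normalization of this measure.

Lemma \ref{le:cocycle} also shows that $\log\abs{\det DF|_{E^u}}$ is cohomologous to a constant $\kappa^u$. By Ruelle's inequality \cite{Ru}, every invariant measure of $F$ has entropy at most $\kappa^u$. The projection of $\mu'$ to $M$ is absolutely continuous, so Pesin's formula for local diffeomorphisms \cite{Liu} shows that $\mu'$ has entropy $\kappa^u$. Thus $H_*\mu'$ is a measure of maximal entropy for $A$ on $X$. By the same argument, so is $m$. The system $(X,A)$ is the natural extension of a mixing Anosov map, so it is expansive and has specification. Its measure of maximal entropy is therefore unique \cite{Bo}, and $\mu'=\mu$.
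\end{proof}

Next we split the lattice.

\begin{lemma}\label{le:split}
For each $n\in\ZZ^2$ there is a normal subgroup $\Gamma'$ of finite index in $\Gamma$ such that $\Gamma'\subset\Lambda_{jn}\Lambda_{-jn}$ for all $j\geq0$.
\end{lemma}
\begin{proof}
The profinite completion of $\Gamma$ is $\prod_pK_p$, where $K_p$ is a compact open subgroup of $N(\QQ_p)$, and $\Gamma=N(\QQ)\cap\prod_pK_p$. The closure of $\Lambda_{jn}$ is the open subgroup $\prod_p(K_p\cap\rho(jn)^{-1}K_p)$. For all but finitely many $p$ we have $\rho(n)K_p=K_p$.

For each remaining prime write $\fn(\QQ_p)=\mathfrak u^+\oplus\mathfrak u^-$, where $\mathfrak u^+$ corresponds to the eigenvalues of $\rho(n)$ with $\abs\lambda_p\leq1$ and $\mathfrak u^-$ to the others. The positive powers of $\rho(n)$ are bounded on $\mathfrak u^+$. This holds even with Jordan blocks, since the characteristic polynomial there has coefficients in $\ZZ_p$. The negative powers are bounded on $\mathfrak u^-$. So for small $Y^\pm\in\mathfrak u^\pm$ we have $\rho(\pm jn)\exp Y^\pm\in K_p$ for all $j\geq0$. The products $\exp Y^+\exp Y^-$ fill a neighborhood of $e$.

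Hence there is an open normal subgroup $U$ contained in $\overline{\Lambda}_{jn}\overline{\Lambda}_{-jn}$ for all $j\geq0$. Put $\Gamma'=\Gamma\cap U$. If $\gamma=k^+k^-$ is such a decomposition of $\gamma\in\Gamma'$, choose $\gamma^+\in\Lambda_{jn}$ very close to $k^+$. Then $(\gamma^+)^{-1}\gamma\in\Gamma\cap\overline{\Lambda}_{-jn}=\Lambda_{-jn}$.
\end{proof}

\begin{proposition}\label{po:descent}
The function $u$ is $\Gamma$-periodic. Hence $H$ commutes with $\Gamma$ and induces a homeomorphism of $M$ homotopic to the identity.
\end{proposition}
\begin{proof}
\noindent\textbf{Step 1}: \emph{Reduction to a linear equation.} Let $N=N_1\supset N_2\supset\cdots$ be the lower central series. We assume that $u$ is $\Gamma$-periodic modulo $N_i$ and prove the same modulo $N_{i+1}$.

Using a smooth section of $N\to N/N_i$, write $u=\sigma\zeta$, where $\sigma$ is H\"older and $\Gamma$-periodic and $\zeta$ takes values in $N_i$. By \eqref{eq:u},
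\[
\zeta=\big[\sigma^{-1}u_n\,\rho(n)^{-1}(\sigma\circ F_n)\big]\cdot\rho(n)^{-1}(\zeta\circ F_n).
\]
The bracket is $\Lambda_n$-periodic and takes values in $N_i$. Project to the vector space $N_i/N_{i+1}$ and then to one of its weight spaces, say of weight $\chi$. We get a vector valued H\"older function $z$ on $X$ such that
\begin{equation}\label{eq:z}
z-\rho(n)^{-1}z\circ F_n\quad\text{is $\Lambda_n$-periodic for every }n\in\ZZ^2.
\end{equation}
It suffices to show that $z$ is $\Gamma$-periodic.

\smallskip
\noindent\textbf{Step 2}: \emph{Two approximations of $z$.} Let $c$ be the constant in \eqref{eq:mix} for a common H\"older exponent of $z$ and $\varrho$. Choose $n$ with $-c\abs n/2<\chi(n)<0$, and let $T$ be the restriction of $\rho(n)$ to the weight space. Since $T^j\to0$, \eqref{eq:z} for $-jn$ gives
\begin{equation}\label{eq:minus}
\sup_{\gamma\in\Lambda_{-jn}}\ \sup_x\abs{z(\gamma x)-z(x)}\to0\qquad\text{as }j\to\infty.
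\end{equation}
Put $R_j=T^{-j}(z\circ F_{jn}-\int z\,d\mu)$. By \eqref{eq:z} for $jn$, the function $z-R_j$ is $\Lambda_{jn}$-periodic. We show that $R_j$ tends to zero weakly.

Let $\mathcal P$ be the space of Lipschitz functions on $N$ that are periodic under some subgroup of finite index in $\Gamma$. Let $\mathfrak m$ be the mean value on the uniform closure of $\mathcal P$. It is invariant under left translation by $\Gamma$, and it agrees with $m$ on continuous functions on $X$. For $\psi\in\mathcal P$, the average of the left translates of $\psi$ by $\Gamma_l$ does not depend on $l$ once $l$ is large. Call it $\psi'$. It is a Lipschitz function on $X$, and $\mathfrak m(R\psi)=\int R\psi'\,dm$ for every continuous $R$ on $X$. By Lemma \ref{le:density}, \eqref{eq:mix} and the choice of $n$,
\begin{equation}\label{eq:plus}
\mathfrak m(R_j\psi)=\int R_j\,\frac{\psi'}{\varrho}\,d\mu=O\big(\norm{T^{-j}}e^{-cj\abs n}\big)\to0.
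\end{equation}

\smallskip
\noindent\textbf{Step 3}: \emph{Periodicity under a subgroup of finite index.} Let $\Gamma'$ be given by Lemma \ref{le:split}. For $\gamma\in\Gamma'$ write $\gamma=\gamma_j^+\gamma_j^-$ with $\gamma_j^\pm\in\Lambda_{\pm jn}$. Then
\[
z(\gamma x)-z(x)=R_j(\gamma x)-R_j(\gamma_j^-x)+\big(z(\gamma_j^-x)-z(x)\big).
\]
Multiply by $\psi\in\mathcal P$ and apply $\mathfrak m$. The last term tends to zero by \eqref{eq:minus}. The first two tend to zero by \eqref{eq:plus}, because $\psi$ has only finitely many left translates by $\Gamma$. So $z(\gamma\,\cdot)-z$ is orthogonal to $\mathcal P$. Its components lie in the uniform closure of $\mathcal P$, so it vanishes. Thus $z$ is $\Gamma'$-periodic.

\smallskip
\noindent\textbf{Step 4}: \emph{Periodicity under $\Gamma$.} Choose $l$ such that $\Gamma'\Gamma_j=\Gamma'\Gamma_l$ for all $j\geq l$. Every $\gamma\in\Gamma_l$ is congruent modulo $\Gamma'$ to some $\gamma_j\in\Gamma_j$, for each $j\geq l$. Hence $z(\gamma x)=z(\gamma_jx)$, which tends to $z(x)$ by continuity on $X$. So $z$ is $\Gamma_l$-periodic, and $z\circ F^l$ is $\Gamma$-periodic. Since $\Lambda_{la}=\Gamma$, \eqref{eq:z} for $la$ shows that $z$ is $\Gamma$-periodic.
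\end{proof}

From now on the last assertion of Lemma \ref{le:cocycle} is available for cocycles over $F_n$ as well. We also write $\mu$ for the projection of $\mu$ to $M$ and for its $\Gamma$-invariant lift to $N$.

\section{Construction of new Anosov elements}\label{sec:5}

Call $n\in\ZZ^2$ \emph{Anosov} if it lies in a chamber and $F_n$ is uniformly hyperbolic on $N$. The element $a$ is Anosov.

For an Anosov element $n$ we use the usual consequences of the Hadamard--Perron theorem \cite[Chapters 6 and 19]{KH}. Their proofs are local and need only bounds on the derivatives of $F_n^{\pm1}$. The bundles $E^s$ and $E^u$ are H\"older. The local stable manifolds are \emph{uniformly smooth}, that is, they are graphs of fixed size with uniformly bounded derivatives of each order. They vary continuously in the $C^1$ topology. Along them, the derivatives of each order of $F_{jn}$ are bounded uniformly in $j\geq0$.

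Let $N^s$ and $N^u$ be the stable and unstable subgroups of $\rho(n)$. They depend only on the chamber, and multiplication $N^u\times N^s\to N$ is a diffeomorphism that carries the product of Haar measures to Haar measure. By \eqref{eq:conj}, the stable leaves of $F_n$ are
\[
W^s(x)=H^{-1}\big(H(x)N^s\big),
\]
and $H^{-1}$ maps small balls in these cosets into local stable manifolds. The same holds for unstable leaves. Both foliations are invariant under the whole action. By Proposition \ref{po:descent} they are also invariant under $\Gamma$.

\begin{lemma}\label{le:contract}
Let $N'$ be a connected $\rho$-invariant subgroup such that the sets $H^{-1}(yN')$ are the leaves of a foliation with uniformly smooth leaves. If $\rho(n)$ contracts $N'$, then $DF_n$ uniformly contracts the tangent bundle of this foliation.
\end{lemma}
\begin{proof}
Let $a_j$ be the supremum of the norm of $DF_{jn}$ on that bundle, and let $\tau=\lim j^{-1}\log a_j$. By submultiplicativity, $a_j\geq e^{\tau j}$. Suppose that $\tau\geq0$.

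Let $\omega:[0,1]\to N$ be a unit speed geodesic of a leaf, and put $\omega_j=F_{jn}\circ\omega$. By \eqref{eq:conj} and Lemma \ref{le:holder}, $\omega_j$ has diameter at most $Ce^{-cj}$. The leaves have bounded second fundamental form. So the chain rule bounds the acceleration of $\omega_j$ in an exponential chart by
\[
Ca_j^2+C\sum_{i<j}a_{j-i-1}a_i^2\leq Ce^{(2\tau+c/4)j}.
\]
Taylor's formula with step $t=e^{-(\tau+c/2)j}$ gives
\[
\abs{\omega_j'(0)}\leq Ce^{-cj}t^{-1}+Cte^{(2\tau+c/4)j}\leq Ce^{(\tau-c/4)j}.
\]
The constants do not depend on $\omega$, so this contradicts $a_j\geq e^{\tau j}$. Hence $\tau<0$.
\end{proof}

Applied to $N^s$ and $N^u$, the lemma shows that if one element of a chamber is Anosov, then all its integer points are Anosov with the same splitting. We then call the chamber Anosov. If $\cC$ is Anosov, so is $-\cC$.

For the rest of this section fix an Anosov chamber $\cC$. A function is \emph{$s$-smooth} if it is $C^\infty$ along the leaves of $W^s$, with uniformly bounded leafwise derivatives of each order. We write $\vol$ for the Riemannian volume on these leaves.

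\begin{lemma}\label{le:jac}
There is a positive H\"older function $w$ on $M$ such that, on every stable leaf, $H$ carries $w^{-1}\vol$ to the Haar measure of the corresponding coset of $N^s$.
\end{lemma}
\begin{proof}
The Jacobians $\abs{\det DF_n|_{E^s}}$ form a H\"older cocycle, which is $\Gamma$-periodic for $n=a$. By Lemma \ref{le:cocycle} there is a positive H\"older function $w$ on $M$ such that $F_n$ multiplies $w^{-1}\vol$ by a constant $e^{\kappa(n)}$. Let $\nu$ be the image of $w^{-1}\vol$ under $H$. It is a $\Gamma$-invariant family of measures on the cosets of $N^s$.

Fix $n\in\cC$ and let $\Delta$ be the Jacobian of $\rho(n)$ on $N^s$. Fix a continuous function $b\geq0$ on $N^s$ with small support and integral one, and put
\[
D_j(y)=\Delta^{-j}\int_{yN^s}b\big(\rho(jn)^{-1}(y^{-1}y')\big)\,d\nu(y').
\]
These are continuous functions on $M$, the function $D_0$ is positive, and
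\[
D_j=(e^{\kappa(n)}/\Delta)^j\,D_0\circ\rho(-jn).
\]
On each coset, $D_j$ is the convolution of $\nu$ with an approximate identity, so it converges weakly to $\nu$. This forces $e^{\kappa(n)}=\Delta$, and it shows that $\nu$ has a bounded density. Hence $D_j$ converges boundedly and in $L^1_{\rm loc}$ on each coset. By Fubini's theorem it converges in $L^2(M)$.

On the other hand, $D_j=D_0\circ\rho(-jn)$ has constant norm in $L^2(m)$ and converges weakly to $\int D_0\,dm$ by Lemma \ref{le:mix}. So $D_0$ is constant, and $\nu$ is a fixed multiple of Haar measure. Rescaling $w$ completes the proof.
\end{proof}

The next lemma turns exponential mixing into smoothness along the leaves.

\begin{lemma}\label{le:smooth}
For every $\theta>0$ there is $\epsilon>0$ with the following property. Let $n\in\cC$, let $z:M\to\RR^l$ be $\theta$-H\"older, and let $T$ be an invertible matrix with $\norm{T^{-j}}\leq Ce^{\epsilon j\abs n}$ for $j\geq0$. Suppose that the functions
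\[
S_j=z-T^{-j}z\circ F_{jn}
\]
have $C^r$ norm at most $C_rK^j$ along stable leaves, for all $r$, with $K$ independent of $r$. Then $z$ is $s$-smooth.
\end{lemma}
\begin{proof}
All estimates below are uniform in the point $x_0$. Near $x_0$ let $t(x)\in E^s(x_0)$ be the projection along $E^u(x_0)$ in an exponential chart. Let $\tau(x)\in N^u$ be defined by $H(x)\in H(x_0)\tau(x)N^s$. Then $(t,\tau)$ is a bi-H\"older coordinate system on a neighborhood of fixed size. Its inverse $(t,\tau)\mapsto\omega_\tau(t)$ parametrizes the local stable manifolds, and it is uniformly smooth in $t$. By Lemma \ref{le:jac},
\[
d\mu=p\,dt\,d\tau
\]
with $p$ positive and H\"older. Let $c$ be the constant in \eqref{eq:mix} for a common H\"older exponent of $z$, $p$ and $\tau$. We take $\epsilon=c/2$.

Let $b_\delta$ be a smooth bump function of integral one, supported in the ball of radius $\delta$ about the origin of the $(t,\tau)$ space. For $t_0$ near $0$, put
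\[
\psi(x)=b_\delta(t(x)-t_0,\tau(x))/p(x).
\]
This is a function on $M$ with $\int\psi\,d\mu=1$ and H\"older norm at most $C\delta^{-K'}$, for a fixed $K'$.

The function $S_j$ is $\Lambda_{jn}$-periodic. Its average $E_0S_j$ over the cosets of $\Lambda_{jn}$ in $\Gamma$ satisfies the same leafwise bounds, since $\Gamma$ acts isometrically and preserves $W^s$. Define
\begin{align*}
z_j(t_0)&=\int_XS_j\psi\,d\mu+T^{-j}\int z\,d\mu\\
&=\iint E_0S_j\big(\omega_\tau(t_0+t)\big)b_\delta(t,\tau)\,dt\,d\tau+T^{-j}\int z\,d\mu .
\end{align*}
The second expression shows that $\norm{z_j}_{C^r}\leq C_rK_1^j$, with $K_1$ independent of $r$ and $\delta$. The first expression and \eqref{eq:mix} give
\[
\abs{z(\omega_e(t_0))-z_j(t_0)}\leq C\delta^{\theta'}+Ce^{-cj\abs n/2}\delta^{-K'}
\]
for some $\theta'>0$. Take $\delta=e^{-\eta j}$ with $\eta>0$ small. Then the right side is at most $Ce^{-\eta'j}$ for some $\eta'>0$. By interpolation, for $i<r$,
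\[
\norm{z_{j+1}-z_j}_{C^i}\leq C_r\,e^{-\eta'j(1-i/r)}K_1^{ji/r}.
\]
For each $i$ this is summable once $r$ is large. So $z\circ\omega_e$ is $C^\infty$, with uniform bounds.
\end{proof}

Now fix a boundary ray $\ell$ of $\cC$. Let $N^{ss}$ be the subgroup that corresponds to the weights which are negative on $\cC$ and on $\ell$. It is normal in $N^s$. Put $V=N^s/N^{ss}$. All weights of $V$ vanish on $\ell$. For a stable leaf $W$ and $y\in H(W)$, define
\[
P:W\to V,\qquad P(x)=y^{-1}H(x)N^{ss}.
\]
Changing $y$ composes $P$ with a left translation of $V$.

\begin{proposition}\label{po:P}
The maps $P$ are $C^\infty$, with uniformly bounded derivatives of each order on the local stable manifold of $H^{-1}(y)$.
\end{proposition}
\begin{proof}
Write $u=u^uu^s$ with $u^u\in N^u$ and $u^s\in N^s$. For $x\in W^s(x_0)$ we have $x^{-1}H(x_0)\in u^u(x)N^s$. So $u^u(x)$ is the $N^u$-component of $x^{-1}H(x_0)$, and $u^u$ is $s$-smooth. It remains to show that $u^s$ is $s$-smooth modulo $N^{ss}$.

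Let $N^s=Z_1\supset Z_2\supset\cdots$ be the preimages of the terms of the lower central series of $V$. Assume that $u^s$ is $s$-smooth modulo $Z_i$. Using a smooth section, write $u^s=\sigma\zeta$. Here $\sigma$ and $\zeta$ are H\"older on $M$ with the same exponent as $u$, the map $\sigma$ is $s$-smooth, and $\zeta$ takes values in $Z_i$. Put $G(x)=xu^u(x)\sigma(x)$, so that $H=G\zeta$. For $n\in\cC$, \eqref{eq:conj} gives
\begin{equation}\label{eq:S}
\zeta=\tilde S_j\cdot\rho(jn)^{-1}(\zeta\circ F_{jn}),\qquad \tilde S_j=G^{-1}\cdot\rho(jn)^{-1}(G\circ F_{jn}),
\end{equation}
where $G^{-1}$ is the pointwise inverse in $N$. The first identity shows that $\tilde S_j$ takes values in $Z_i$ and grows at most exponentially in $j$. For $x$ in the local stable manifold of $x_0$,
\[
\tilde S_j(x)=\big[G(x)^{-1}G(x_0)\big]\cdot\tilde S_j(x_0)\cdot\rho(jn)^{-1}\big[G(F_{jn}x_0)^{-1}G(F_{jn}x)\big].
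\]
Both brackets have leafwise $C^r$ norm bounded independently of $j$ and $x_0$. In exponential coordinates $\rho(jn)^{-1}$ is linear and the group law is polynomial. So $\tilde S_j$ has leafwise $C^r$ norm at most $C_rK^j$, with $K$ independent of $r$.

Project \eqref{eq:S} to the vector space $Z_i/Z_{i+1}$, and let $T$ be the action of $\rho(n)$ there. Its weights vanish on $\ell$. So we can choose $n\in\cC$ with direction so close to $\ell$ that $\norm{T^{-j}}\leq Ce^{\epsilon j\abs n}$. Lemma \ref{le:smooth} shows that $\zeta$, and hence $u^s$, is $s$-smooth modulo $Z_{i+1}$. The proposition follows by induction.
\end{proof}

\begin{lemma}\label{le:sub}
The maps $P$ are submersions, uniformly in the point and the leaf.
\end{lemma}
\begin{proof}
Let $q=\dim V$, which we may assume positive. Let $\Omega$ be the pullback by $P$ of an invariant volume form on $V$. It is a well defined leafwise $q$-form, and $F_n^*\Omega=\det(\rho(n)|_V)\,\Omega$. By Proposition \ref{po:P}, $J=\norm\Omega$ is uniformly Lipschitz along leaves. It is also continuous on $M$: the maps $P$ are bounded in $C^2$ and depend continuously on the leaf in $C^0$, hence in $C^1$. By compactness it suffices to show that $J$ has no zero. Suppose that $J(x_0)=0$, and put $y=H(x_0)$.

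We first show that $J$ vanishes on $H^{-1}(yN^{ss})$. Let $x$ be a point of this set. The weights of $N^{ss}$ are negative on $\ell$. By Lemma \ref{le:holder} there is $c>0$, independent of $n\in\cC$ with direction near $\ell$, such that
\[
d(F_{jn}x,F_{jn}x_0)\leq Ce^{-cj\abs n}.
\]
For large $j$ these two points lie in one local stable manifold, and $J(F_{jn}x_0)=0$. Since $DF_{jn}|_{E^s}$ is bounded,
\[
J(x)\leq C\abs{\det\rho(n)|_V}^{-j}J(F_{jn}x)\leq C\abs{\det\rho(n)|_V}^{-j}e^{-cj\abs n}.
\]
If the direction of $n$ is close enough to $\ell$, the right side tends to zero. So $J(x)=0$.

Use a smooth section of $N^s\to V$ and the exponential map of $N^{ss}$ to identify $yN^s$ with $V\times\RR^{q'}$. On the leaf $W$ of $x_0$ we can then write $H=(P,Q)$, with $Q$ continuous. Let $B_\delta$ be the closed ball of radius $\delta\leq1$ about the identity of $V$, let $B$ be the closed unit ball of $\RR^{q'}$, and put
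\[
U_\delta=H^{-1}(B_\delta\times B)\subset W.
\]
Lemma \ref{le:jac} gives $\vol(U_\delta)\leq C\delta^q$. Choose a smooth map $Q'$ with $\abs{Q'-Q}\leq1/4$ on $U_1$. For each $v\in B_\delta$, the map $\zeta\mapsto Q'(H^{-1}(v,\zeta))$ is within $1/4$ of the identity on $B$. By Brouwer's theorem its image contains $\frac12B$. So the smooth map $(P,Q')$ sends $U_\delta$ onto a set containing $B_\delta\times\frac12B$. Its Jacobian is at most $CJ$, and therefore
\[
c\delta^q\leq\int_{U_\delta}J\,d\vol\leq C\delta^q\sup_{U_\delta}J.
\]
As $\delta\to0$ the compact sets $U_\delta$ decrease to a subset of $H^{-1}(yN^{ss})$, so the supremum tends to zero. This is a contradiction.
\end{proof}

\begin{proposition}\label{po:cross}
Every chamber is Anosov.
\end{proposition}
\begin{proof}
Let $\cC'$ be the chamber adjacent to $\cC$ along $\ell$, and let $n'\in\cC'$ be an integer point. Then $\rho(n')$ contracts $N^{ss}$ and expands $V$.

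By Lemma \ref{le:sub}, the fibers $H^{-1}(yN^{ss})$ of the maps $P$ form a foliation with uniformly smooth leaves. Its tangent bundle is $E^{ss}=\ker DP\subset E^s$. By Lemma \ref{le:contract}, $DF_{n'}$ uniformly contracts $E^{ss}$. On $E^s/E^{ss}$, the derivative $DP$ conjugates $DF_{n'}$ to the action of $\rho(n')$ on the Lie algebra of $V$. So this quotient is uniformly expanded. The graph transform gives a continuous invariant complement of $E^{ss}$ in $E^s$, uniformly transverse to $E^{ss}$. Thus $DF_{n'}$ is uniformly hyperbolic on $E^s$.

The same argument for $-\cC$, $-\ell$ and $-n'$ shows that $DF_{n'}$ is uniformly hyperbolic on $E^u$. So $\cC'$ is Anosov. Every chamber is reached from the chamber of $a$ by finitely many such steps.
\end{proof}

\section{Proof of Theorem \ref{th:1} and the corollaries}\label{sec:6}

\begin{proof}[Proof of Theorem \ref{th:1}]
Let $\chi$ be a weight, and let $N^{[\chi]}$ be the subgroup that corresponds to the positive multiples of $\chi$. Choose a ray $\ell$ of $\ker\chi$, and let $\cC$ and $\cC'$ be the two chambers bounded by $\ell$, with $\chi<0$ on $\cC$. In the notation of Section \ref{sec:5}, $N^{[\chi]}$ projects isomorphically onto $V$.

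For an integer point $n'\in\cC'$, we have seen that $F_{n'}$ is uniformly hyperbolic along the stable leaves of $\cC$. The Hadamard--Perron theorem, applied inside these leaves, gives uniformly smooth local unstable manifolds, uniformly transverse to $E^{ss}$. The map $H$ sends each of them into a coset of $N^{[\chi]}$. By Proposition \ref{po:P} and Lemma \ref{le:sub}, it does so by a smooth local diffeomorphism with uniform bounds. Hence $h=H^{-1}$ is $C^\infty$ along the cosets of $N^{[\chi]}$, with uniformly bounded derivatives.

Choose a basis $Y_1,\dots,Y_d$ of $\fn$ consisting of weight vectors, and regard its elements as vector fields on $M$. For $\varphi\in C^\infty(M)$ and every $r$, the function $\sum_iY_i^{2r}(\varphi\circ h)$ is bounded. The operator $\sum_iY_i^{2r}$ is elliptic, so $\varphi\circ h$ lies in every Sobolev space. Thus $h$ is a smooth homeomorphism of $M$. By Lemma \ref{le:density} it carries Haar measure to a measure with positive continuous density, so its Jacobian does not vanish. Therefore $H$ is a $C^\infty$ diffeomorphism.

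Finally, let $\Phi$ be a lift of any element of $\alpha$. Then $\Phi F=\gamma F\Phi$ for some $\gamma\in\Gamma$. So $\phi=H\Phi H^{-1}$ satisfies $\phi A=\gamma A\phi$, and it is affine by Lemma \ref{le:affine}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
Apply the above construction to the lifted action. There is an endomorphism $\vartheta$ of $\pi$ with $F\delta=\vartheta(\delta)F$ and $\vartheta(\Gamma)\subset\Gamma$. For $\delta\in\pi$ put $\delta'=H\delta H^{-1}$. Then $A\delta'A^{-1}=\vartheta(\delta)'$, and $\gamma'=\gamma$ for $\gamma\in\Gamma$.

If $\vartheta^j(\delta)=\gamma\delta$ with $j\geq1$ and $\gamma\in\Gamma$, then $\delta'A^j=\gamma^{-1}A^j\delta'$, and $\delta'$ is affine by Lemma \ref{le:affine}. Since $\pi/\Gamma$ is finite, every $\delta$ has an iterate $\vartheta^i(\delta)$ of this kind. So $\pi'=H\pi H^{-1}$ consists of affine maps, and $H$ induces a diffeomorphism onto the infranilmanifold $\pi'\backslash N$.

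If $\Phi$ lifts an element of $\alpha$, then $\phi=H\Phi H^{-1}$ satisfies $\phi A=\delta'A\phi$ for some $\delta\in\pi$. It is equivariant under a subgroup of finite index in $\Gamma$. The linear part of $(\delta'A)^j$ differs from $A^j$ by an automorphism from a fixed finite set, so $\delta'A$ has hyperbolic linear part. Lemma \ref{le:affine} shows that $\phi$ is affine.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
Let $A$ and $B$ be the linear parts of $f$ and $g$. By irreducibility, $B$ lies in the field $\QQ[A]$, and the joint eigenvalues are given by the embeddings of this field. If there is no relation $B^q=A^p$ with $q\geq1$, then the action has no rank one factor and Theorem \ref{th:1} applies.

Otherwise replace $g$ by a power that has a common fixed point with $f$. As in Section \ref{sec:red}, one homeomorphism of $\RR^d$ conjugates the two lifts fixing this point to their linear parts. So the relation between the linear parts holds for the lifts, and hence for the maps.
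\end{proof}

\end{document}
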